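\documentclass[11pt,a4paper,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\im}{{\rm i}}
\newcommand{\e}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\bs}{\boldsymbol{\sigma}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\dist}{dist}
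\DeclareMathOperator{\diag}{diag}

\title{\bf Quasi-periodic solutions for the Hamiltonian derivative wave equation on tori of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.}
We construct small amplitude quasi-periodic solutions, with any number of frequencies, for the Hamiltonian derivative wave equation and for the semi-relativistic nonlinear Schr\"odinger equation on $\T^d$. The equations are autonomous, no external parameter is added, and the mass is any number in an explicit set of full measure. Such solutions were obtained for $d=1$ by Berti, Biasco and Procesi. For $d\geq2$ the available methods require a nonlinearity which gains a derivative. Our main tool is a Magnus normal form along the light rays, which confines high frequency waves in Fourier space even though the perturbation is much larger than the small divisors.

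\tableofcontents

\section{Introduction}

On the torus $\T^d:=(\R/2\pi\Z)^d$, with $d\geq1$ arbitrary, we study the Hamiltonian derivative wave equation
\begin{equation}\label{DNLW}
y_{tt}-\Delta y+my+f(Dy)=0\,,\qquad D:=\sqrt{-\Delta+m}\,.
\end{equation}
In the unknown $u:=Dy+\im y_t$ it becomes a particular case of
\begin{equation}\label{HW}
\im u_t=Du+\pa_{\bar u}H(u,\bar u)\,.
\end{equation}
This class also contains the semi-relativistic, or massive half-wave, equation $\im u_t=Du\pm|u|^2u$. We make three assumptions. The function $H$ is analytic near the origin, with
\begin{equation}\tag{\bf H}\label{assH}
H(u,\bar u)=\sum_{p+q\geq4}h_{pq}u^p\bar u^q\,,\qquad h_{pq}=h_{qp}\in\R\,,\qquad g:=2h_{22}\neq0\,.
\end{equation}
The mass $m>0$ is such that for each $q\in\N$ there is $\tau(q)$ with
\begin{equation}\tag{\bf M}\label{assM}
|P(m)|\geq(2\,{\rm ht}\,P)^{-\tau(q)}\qquad\forall\,P\in\Z[X]\setminus\{0\}\,,\ \deg P\leq q\,,
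\end{equation}
where ${\rm ht}\,P$ is the largest modulus of a coefficient. Finally, we excite $\nu\geq1$ Fourier modes with
\begin{equation}\tag{\bf J}\label{assJ}
j_1,\dots,j_\nu\in\Z^d\,,\qquad |j_i|\neq|j_k|\quad\text{for }i\neq k\,.
\end{equation}
Condition \eqref{assM} holds for almost every $m$ by the Borel--Cantelli lemma. It holds for $m=e$ and $m=\pi$ by \cite{Mahler}.

Our aim is to prove that most of the small linear oscillations supported on these modes continue to quasi-periodic solutions of \eqref{HW}. The difficulty is that the dispersion law is asymptotically linear, while the nonlinearity has no smoothing effect.

The idea we start from comes from the work of Franzoi \cite{Fr} on a linear wave equation on the circle with a fast driving of arbitrary size, which builds on \cite{FM,ADHH}. There, a \emph{Magnus normal form} removes a perturbation that is not small by integrating it along the fast flow only. The terms left over are controlled because commutators of pseudodifferential operators gain one order. No fast driving is present in \eqref{HW}. However, a wave packet of high frequency travels along a light ray much faster than it disperses, and we let this transport play the role of the fast flow.

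\medskip

KAM theory for wave equations began, for $d=1$ and nonlinearities without derivatives, with \cite{Ku,Wa,CW}. The question of admitting derivatives is discussed in \cite{Cr}. For $d=1$ it was answered by Berti, Biasco and Procesi, first for equation \eqref{DNLW} in \cite{BBP1} and then for reversible equations in \cite{BBP2}. Reducibility of the linear equation on the circle is now known even for perturbations of order two \cite{BFPT}. All these proofs use the fact that there are only two directions of propagation.

For $d\geq2$, quasi-periodic solutions of wave equations were obtained by multiscale analysis. Bourgain \cite{Bo} uses external parameters, Berti and Bolle treat forced equations \cite{BB1} and autonomous equations with a potential \cite{BB2}, and Wang \cite{Wang} considers Klein--Gordon equations without parameters. In these works the nonlinearity contains no derivatives; see also the account in \cite[Section 1]{BFPT}. In the variables of \eqref{HW} it then carries a factor $D^{-1}$. The singular Fourier sites therefore lie at distance $O(|j|^{-1})$ from the light cone, and they split into well separated clusters. For \eqref{HW} they fill a layer of fixed thickness around the cone, and that separation argument is lost.

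Derivatives in the nonlinearity have been handled in higher dimension for equations with a different structure. We mention the forced Kirchhoff equation \cite{CM}, whose leading coefficient does not depend on $x$, the forced Euler equation \cite{BM}, and gravity water waves \cite{FMT}, whose dispersion is sublinear. Quasi-linear Schr\"odinger equations with at most $d$ frequencies are treated in \cite{YY}. To our knowledge, the problem for \eqref{DNLW} and \eqref{HW} has remained open in every dimension $d\geq2$.

\subsection{Main result}

Let $\lambda(j):=\sqrt{|j|^2+m}$ and let $J$ be the $d\times\nu$ matrix with columns $j_1,\dots,j_\nu$. For $\xi\in[1,2]^\nu$ and $\e>0$ we set
\begin{equation}\label{omega}
\omega=\omega(\xi):=\omega^0+\e^2\mathbb A\xi\,,\qquad \omega^0_i:=\lambda(j_i)\,,\qquad \mathbb A_{ik}:=g\,(2-\delta_{ik})\,.
\end{equation}
The matrix $\mathbb A$ is invertible.

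\begin{thm}\label{thm:main}
Let $d,\nu\geq1$ and assume \eqref{assH}, \eqref{assM}, \eqref{assJ}. Fix $\kappa\in(0,1)$ and $s\geq0$. There exist $\e_*,C>0$ and, for each $\e\in(0,\e_*)$, a set $\mathcal C_\e\subset[1,2]^\nu$ with $\meas(\mathcal C_\e)\geq1-\kappa$, having the following property. For each $\xi\in\mathcal C_\e$ the vector $\omega(\xi)$ is Diophantine, and equation \eqref{HW} has a solution
\begin{equation}\label{ansatz}
u(t,x)=U(J^Tx-\omega t)\,,\qquad U\in C^\infty(\T^\nu,\C)\,,
\end{equation}
such that
\[
\Big\|U(\vf)-\e\sum_{i=1}^\nu\sqrt{\xi_i}\,e^{\im\vf_i}\Big\|_{H^s(\T^\nu)}\leq C\e^2\,.
\]
\end{thm}

\begin{rem}
If $\nu>d$, then $J\ell=0$ for some $\ell\in\Z^\nu\setminus\{0\}$. Since $\omega\cdot\ell\neq0$, the solution \eqref{ansatz} is not stationary in any moving frame.
\end{rem}

\begin{rem}
Theorem \ref{thm:main} is an existence result. We make no claim about linear stability, which for $d=1$ is part of \cite{BBP1}. The Hamiltonian structure is used in an essential way, so the equations of \cite{BBP2} are not covered.
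\end{rem}

The proof is completed in Section \ref{sec:end}. To return to \eqref{DNLW}, choose $H=2\int_0^{(u+\bar u)/2}f$ and set $y:=D^{-1}{\rm Re}\,u$.

\begin{cor}
Let $f(z)=f_3z^3+O(z^4)$ be real analytic, with $f_3\neq0$, and assume \eqref{assM}, \eqref{assJ}. Let $g:=3f_3/8$. For $\e$ and $\xi$ as in Theorem \ref{thm:main}, equation \eqref{DNLW} has a smooth quasi-periodic solution with frequency vector $\omega(\xi)$, of the form
\[
y(t,x)=\e\sum_{i=1}^\nu\frac{\sqrt{\xi_i}}{\lambda(j_i)}\cos(j_i\cdot x-\omega_it)+O(\e^2)\,.
\]
\end{cor}

\subsection{Scheme of the proof}

We solve for the Fourier coefficients of $U$ by an iteration of Newton type, as in \cite{CW,Bo}. At each step we must show that the linearized operator can be approximately inverted without spreading much in Fourier space.
\\[1mm]
\noindent{\bf The Magnus normal form.}
Near a large space frequency $j$, the linearized operator is essentially the transport operator with velocity $\varpi=J^Tj/|j|-\omega$, plus a potential and a weak dispersive term. For $d\geq2$ the direction $j/|j|$ varies continuously. Hence the divisors $\varpi\cdot h$, $h\in\Z^\nu$, can be far smaller than the potential, whatever the choice of $\omega$. In Section \ref{sec:magnus} we remove the non-resonant harmonics by a Magnus normal form. Its generators are large, but their commutators are small. The remaining harmonics span a subspace on which the dispersion is strictly convex, and this confines the wave. Confinement by convexity is Nekhoroshev's mechanism \cite{Ne}; see \cite{BLM} for a quantum version. As in \cite{Bo,BB1}, the required non-degeneracy comes from a quadratic Diophantine condition on $\omega$.
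\\[1mm]
\noindent{\bf The Melnikov conditions and the Krein signature.}
The confinement regions are large, so we do not estimate determinants on them. Instead, we prove by induction on the scale that each approximate null vector either has a definite Krein signature or is concentrated on a translate of the excited modes. This gives enough transversality in $\omega$ to impose second order Melnikov conditions. These conditions lose powers of the frequency, and the loss is paid for by the arbitrary accuracy of the normal form. They leave a single resonant region at each scale, in the spirit of \cite{FSW}. Assumption \eqref{assJ} and the study of the finite resonant blocks at the first scale follow \cite{EGK}.
\\[1mm]
\noindent{\bf The iteration.}
Each approximate inverse is used many times before the operator is updated. Consecutive scales can then be very far apart. As a result, every linearized operator has finite range, and only $\ell^2$ bounds and the size of the supports have to be tracked.

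\section{Functional settings}

\subsection{The equation on the lattice}

Let $B(k,r):=\{\ell\in\Z^\nu:|\ell-k|\leq r\}$. We write $\|\cdot\|$ for the $\ell^2$ norm and for the corresponding operator norm, $1_X$ for the indicator function of $X$, and $\|v\|_X:=\|1_Xv\|$. An operator has \emph{range} $L$ if its entries vanish for $|\ell-\ell'|>L$.

We look for $U=\sum_\ell u_\ell e^{\im\ell\cdot\vf}$ with real coefficients, so that $\overline{U(\vf)}=U(-\vf)$. From now on $u$ denotes the sequence $(u_\ell)_{\ell\in\Z^\nu}$. The function \eqref{ansatz} solves \eqref{HW} if $F(u,\omega)=0$, where
\begin{equation}\label{defF}
F(u,\omega)_\ell:=\big(\lambda(J\ell)-\omega\cdot\ell\big)u_\ell+\big[\pa_{\bar u}H\big(U(\vf),U(-\vf)\big)\big]_\ell\,.
\end{equation}
This expression is holomorphic in $(u,\omega)$.

We also use sequences $v=(v_+,v_-):\Z^\nu\to\C^2$, and we call a pair $(\ell,\sigma)\in\Z^\nu\times\{\pm\}$ a \emph{site}. Let $\bs:=\diag(1,-1)$. For real $u$, $\omega$, $\theta$, with $|\omega-\omega^0|\leq1$, we define
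\begin{equation}\label{defL}
\cL(\theta):=\begin{pmatrix}p_+&0\\0&p_-\end{pmatrix}+T\,,\qquad p_\pm(\ell):=\lambda(J\ell)\mp(\theta+\omega\cdot\ell)\,.
\end{equation}
Here $T$ is the convolution with the Fourier coefficients of
\[
\begin{pmatrix}H_{u\bar u}&H_{\bar u\bar u}\\H_{uu}&H_{u\bar u}\end{pmatrix}(U,\bar U)\,,
\]
and $|T|_1$ denotes the sum of the norms of these coefficients. The operator $\cL(\theta)=\cL(0)-\theta\bs$ is real and self-adjoint. A translation by a vector $\ell$ of
\[
\Gamma:=\{\ell\in\Z^\nu:J\ell=0\}
\]
transforms it into $\cL(\theta+\omega\cdot\ell)$. Since $J\Z^\nu$ is a lattice, we have
\begin{equation}\label{distGamma}
\dist(\ell,\Gamma)\leq C|J\ell|\qquad\forall\,\ell\in\Z^\nu\,.
\end{equation}
To a scalar sequence $h$ we associate $\mathbf h(\ell):=(h_\ell,h_{-\ell})$, and we call such vectors \emph{symmetric}. They form a reducing subspace for $\cL(0)$, and $D_uF(u,\omega)h=(\cL(0)\mathbf h)_+$.

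\begin{defn}
A \emph{$\gamma$-quasimode} of $\cL(\theta)$ is a finitely supported vector $\psi$ with $\|\psi\|=1$ and $\|\cL(\theta)\psi\|\leq\gamma$. Its \emph{Krein signature} is $\la\psi,\bs\psi\ra$.
\end{defn}

\begin{lem}\label{lem:ell}
{\bf (Elliptic estimate).}
Let $p$ be a diagonal operator and $W$ an operator of range $L$, both acting on sequences indexed by a set $\mathcal Z\subseteq\Z^\nu$. Let $X\subseteq\mathcal Z$, $q\in\N$, and let $X'$ be the $qL$-neighbourhood of $X$ in $\mathcal Z$. If the entries of $p$ on $X'$ have modulus at least $\Theta\geq2\|W\|$, then
\[
\|v\|_X\leq2\Theta^{-1}\|(p+W)v\|_{X'}+(\|W\|/\Theta)^q\|v\|_{X'}\,.
\]
\end{lem}
\begin{proof}
Let $X_i$ be the $iL$-neighbourhood of $X$. It suffices to iterate the inequality $\Theta\|v\|_{X_i}\leq\|(p+W)v\|_{X'}+\|W\|\|v\|_{X_{i+1}}$.
\end{proof}

\begin{lem}\label{lem:sign}
{\bf (Signature at high frequency).}
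There is $c_0>0$ such that, for all $\theta$ and $k$ with $\rho:=|Jk|>0$, one of the functions $p_\pm$ is at least $\rho/2$ on $\{\ell\in\R^\nu:|\ell-k|\leq c_0\rho\}$. If $\|T\|\leq1$, every $1$-quasimode $\psi$ supported in $B(k,c_0\rho)$ satisfies $|\la\psi,\bs\psi\ra|\geq1-32\rho^{-2}$.
\end{lem}
\begin{proof}
The functions $p_\pm$ are uniformly Lipschitz, and $p_+(k)+p_-(k)\geq2\rho$. This proves the first claim. The corresponding component of $\psi$ then has norm at most $4/\rho$.
\end{proof}

\subsection{Slowly varying symbols}

Let $1\leq N\leq r$. We write $W=\cO(\alpha)$ if $W$ acts on \emph{scalar} sequences by
\[
(Wv)(\ell)=\sum_{|h|\leq CN}w_h(\ell)\,v(\ell-h)\,,\qquad \sum_h\sup_{\R^\nu}|\pa^\beta w_h|\leq C_\beta\,\alpha\,r^{-|\beta|}\quad\forall\,\beta\,,
\]
where $w_h\in C^\infty(\R^\nu)$ and the constants do not depend on $N,r,\alpha$.

\begin{lem}\label{lem:calc}
{\bf (Composition and commutator).}
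If $W=\cO(\alpha)$ and $W'=\cO(\alpha')$, then $\|W\|\leq C\alpha$, $WW'=\cO(\alpha\alpha')$ and $[W,W']=\cO(\alpha\alpha'N/r)$.
\end{lem}
\begin{proof}
The first two claims are immediate. The pair $(h,h')$ contributes to the commutator the coefficient
\[
w_h(\ell)\big(w'_{h'}(\ell-h)-w'_{h'}(\ell)\big)-w'_{h'}(\ell)\big(w_h(\ell-h')-w_h(\ell)\big)\,,
\]
to which we apply the mean value theorem.
\end{proof}

\subsection{Non-resonance and non-degeneracy}

The next two results are proved in Appendix \ref{app}.

\begin{lem}\label{lem:arith}
{\bf (Diophantine properties).}
There exist $\tau_*,\tau_0\geq1$, independent of $\e$, such that the following holds.
\\[1mm]
$(i)$ The numbers $\sqrt{n+m}$, $n=0,1,2,\dots$, are linearly independent over $\mathbb Q$. If $N\geq2$ and $h\in\Z^\nu$, $j,j'\in\Z^d$ have length at most $N$, then $\omega^0\cdot h\pm\lambda(j)\pm\lambda(j')$ is either zero or at least $N^{-\tau_*}$ in modulus.
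\\[1mm]
$(ii)$ For $\e$ small and $\xi\in[1,2]^\nu$ outside a set of measure $O(\e)$, the vector $\omega=\omega(\xi)$ satisfies
\begin{equation}\label{dioph}
|n_0-\mathsf S\omega\cdot\omega|\geq N^{-\tau_0}
\end{equation}
for all $N\geq2$, all integers $|n_0|\leq N$, and all positive semidefinite symmetric integer matrices $\mathsf S\neq0$ with entries bounded by $N$.
\end{lem}

The choice $n_0=0$, $\mathsf S=hh^T$ in \eqref{dioph} shows that $\omega$ is Diophantine. Next, let
\begin{equation}\label{defM}
M_{ik}(\xi):=\sqrt{\xi_i\xi_k}\,(2-\delta_{ik})\,,
\end{equation}
and let $M_I$ be the principal submatrix with indices in $I\subseteq\{1,\dots,\nu\}$.

\begin{lem}\label{lem:blocks}
{\bf (Resonant blocks).}
There exist a compact set $\mathcal K\subset[1,2]^\nu$ with $\meas(\mathcal K)\geq1-\kappa/2$ and a constant $c_*\in(0,1/5)$ with the following property. Let $\xi\in\mathcal K$, $t\in\R$, let $\Sigma$ be a diagonal matrix with entries $\pm1$, and let $z\in\C^I$ be a unit vector. If $\|(M_I(\xi)-t\Sigma)z\|\leq c_*$, then $|\la z,\Sigma z\ra|\geq2c_*$.
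\end{lem}

\section{The Magnus normal form}\label{sec:magnus}

In this section $\omega$ satisfies \eqref{dioph}, and $T$ is any self-adjoint convolution operator of range $N$ with $|T|_1\leq1$. We show that a solution of $\cL(\theta)v=0$ is negligible at a point of high frequency, unless a quasimode is supported nearby.

\begin{thm}\label{thm:high}
{\bf (Localization at high frequency).}
There is an integer $A=A(\nu,\tau_0)\geq2$ such that the following holds for each $b\in\N$ and $N\geq N_*(b)$. Let $\theta\in\R$, $\gamma\in(0,1]$, and let
\[
k\in\Z^\nu\,,\qquad\rho:=|Jk|\geq N^A\,,\qquad B:=B(k,\rho/N)\,.
\]
If $\cL(\theta)$ has no $\gamma$-quasimode supported in $B$, then every sequence $v$ satisfies
\begin{equation}\label{high}
|v(k)|\leq C_b\,\gamma^{-1}\big(\|\cL(\theta)v\|_B+N^{-b}\|v\|_B\big)\,.
\end{equation}
\end{thm}

We first separate the resonant harmonics from the others.

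\begin{lem}\label{lem:res}
{\bf (Resonant subspace).}
There are integers $a_1\geq1$ and $a\geq a_1+6$, depending only on $\nu,\tau_0$, such that the following holds for $N$ large. Let $\hat\jmath\in\R^d$ be a unit vector and $\varpi:=J^T\hat\jmath-\omega$. Then there exist a subspace $\Lambda\subseteq\R^\nu$ and $\mu\in[N^{-(\nu+1)a},N^{-a}]$ such that:
\\[1mm]
$(i)$ $|\varpi\cdot h|\geq\mu$ for all $h\in\Z^\nu\setminus\Lambda$ with $|h|\leq N^2$;
\\[1mm]
$(ii)$ for each $y\in\Lambda$ there is $t\geq|y|/(\nu N^2)$ with
\[
|\varpi\cdot y|\leq\nu N^{-a}\mu\,t\,,\qquad |Jy|^2-(\hat\jmath\cdot Jy)^2\geq N^{-a_1}t^2\,.
\]
\end{lem}
\begin{proof}
Let $\Lambda_i$ be the span of the integer vectors $h$ with $|h|\leq N^2$ and $|\varpi\cdot h|<N^{-ia}$. These spaces decrease with $i$, so $\Lambda_i=\Lambda_{i+1}$ for some $1\leq i\leq\nu+1$. We set $\Lambda:=\Lambda_i$ and $\mu:=N^{-ia}$, which gives $(i)$.

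For $(ii)$ we may assume $\Lambda\neq\{0\}$. Let $\mathsf H$ be a matrix whose columns form a basis of $\Lambda$ made of integer vectors with $|h|\leq N^2$ and $|\varpi\cdot h|\leq N^{-a}\mu$. In the rest of this proof, the exponents $C$ depend only on $\nu$ and $\tau_0$.

We claim that $J\mathsf H$ is injective. Otherwise Cramer's rule gives a non-zero integer combination $h$ of the columns of $\mathsf H$, with coefficients at most $N^C$, such that $Jh=0$. Then $|\omega\cdot h|=|\varpi\cdot h|\leq N^{C-a}$, which contradicts \eqref{dioph} for $a$ large.

Thus $\mathsf G_0:=(J\mathsf H)^TJ\mathsf H$ is a positive definite integer matrix. We have
\[
\det\big(\mathsf G_0-\mathsf H^T\omega\,\omega^T\mathsf H\big)=\det\mathsf G_0-\mathsf S\omega\cdot\omega\,,\qquad \mathsf S:=\mathsf H\,{\rm adj}(\mathsf G_0)\,\mathsf H^T\,,
\]
and by \eqref{dioph} this number is at least $N^{-C}$ in modulus. The matrix on the left differs by at most $N^{C-a}$ from the positive semidefinite matrix
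\[
\mathsf G:=\mathsf G_0-(J\mathsf H)^T\hat\jmath\,\hat\jmath^{\,T}J\mathsf H\,.
\]
For $a$ large we get $\det\mathsf G\geq N^{-C}$. Since $\|\mathsf G\|\leq N^C$, it follows that $\mathsf G\geq N^{-a_1}$, with $a_1$ independent of $a$. To conclude, write $y=\mathsf Hz$ and take $t:=|z|$.
\end{proof}

In the next lemma the perturbation has size one, whereas the divisors may be as small as $\mu$. As in \cite{Fr}, only the fast part $\varpi\cdot\ell$ enters the homological equation.

\begin{lem}\label{lem:magnus}
{\bf (Magnus normal form).}
Let $\varpi,\Lambda,\mu$ be as in Lemma \ref{lem:res}, let $r\mu\geq N^2$, and let
\[
p(\ell)=c+\varpi\cdot\ell+\Phi(\ell)\,,\qquad \Phi=\cO(r\mu/N^2)\,,\qquad W=W^*=\cO(1)\,,
\]
with $c$ and $\Phi$ real. For $b\in\N$ and $N\geq N_*(b)$ there exist a unitary operator $\cU$ and $Z=Z^*=\cO(1)$, with coefficients $z_h=0$ for $h\notin\Lambda$, such that
\begin{align}
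&\|\cU^*(p+W)\,\cU-(p+Z)\|\leq C_bN^{-b}\,,\label{nf}\\
&\|1_X\,\cU\,1_{X'}\|\leq N^{-b}\qquad\text{whenever }\dist(X,X')\geq N^2/\mu\,.\label{local}
\end{align}
\end{lem}
\begin{proof}
Consider $P=p+Z+W$, where $Z$ is as in the statement and $W=W^*=\cO(\alpha)$ with $\alpha\leq1$. Initially $Z=0$ and $\alpha=1$. Let $W^\Lambda$ be the part of $W$ with harmonics in $\Lambda$. Define $Y$ by the coefficients $-w_h/(\varpi\cdot h)$ for $h\notin\Lambda$, and $0$ for $h\in\Lambda$. All the harmonics satisfy $|h|\leq C_bN\leq N^2$, so
\[
Y=-Y^*=\cO(\alpha/\mu)\,,\qquad [\varpi\cdot\ell,Y]=W^\Lambda-W\,.
\]
Since $\Phi+Z+W=\cO(r\mu/N^2)$, Lemma \ref{lem:calc} gives
\[
[P,Y]=W^\Lambda-W+\cO(\alpha/N)\,.
\]
Each further commutator with $Y$ gains a factor $N/(\mu r)\leq1/N$.

We expand $e^{-Y}Pe^Y$ in commutators up to order $b$. The operators $e^{tY}$ are unitary, and they preserve the domain of $P$ because $[P,Y]$ is bounded. Hence the integral remainder has norm at most $C_bN^{-b}$. Up to this remainder, $e^{-Y}Pe^Y$ has the same form as $P$, with $Z+W^\Lambda$ in place of $Z$ and $\alpha/N$ in place of $\alpha$. After $b$ steps we obtain \eqref{nf}, with $\cU=e^{Y_1}\cdots e^{Y_b}$.

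Finally, we expand these exponentials in power series. Only terms of total degree $i\geq N/(C_b\mu)$ contribute to \eqref{local}. Their sum is bounded by $\sum_{i\geq N/(C_b\mu)}(C_b/\mu)^i/i!$, which is less than $N^{-b}$ for $N$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:high}]
Let $A:=3(\nu+2)a+10$. We write $\cL:=\cL(\theta)$ and
\[
\cE:=\|\cL v\|_B+N^{-b}\|v\|_B\,.
\]
Constants may depend on $b$. By Lemma \ref{lem:sign} we can assume $p_-\geq\rho/2$ for $|\ell-k|\leq\rho/N$. In the other case we exchange the two components and change the signs of $\theta$ and $\omega$, which preserves \eqref{dioph}.

If $|p_+(k)|>N^3$, then $|p_\pm|\geq N$ on $B(k,N^2)$, and \eqref{high} follows from Lemma \ref{lem:ell}. So let $|p_+(k)|\leq N^3$. We apply Lemma \ref{lem:res} with $\hat\jmath:=Jk/\rho$ and set
\[
r:=\rho\mu/N^2\,,\qquad r_0:=2N^2/\mu\,,\qquad y:=\ell-k\,.
\]
The choice of $A$ ensures that
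\begin{equation}\label{sizes}
N^{-a-3}\mu r\geq Nr_0\,.
\end{equation}

\noindent{\bf Step I) Reduction to a scalar operator.}
Let $\zeta$ be a smooth cut-off at scale $r$, equal to $1$ for $|y|\leq2r$ and to $0$ for $|y|\geq3r$. We define
\[
G_0:=\zeta/p_-\,,\qquad G:=\sum_{i<b}G_0(-T_{--}G_0)^i\,,\qquad W:=T_{++}-T_{+-}GT_{-+}\,.
\]
Then $G=\cO(1/\rho)$ and $W=W^*=\cO(1)$. On $B(k,3r/2)$, the operator $G$ inverts $p_-+T_{--}$ on both sides, up to an error of norm at most $(2/\rho)^b$. We also define
\[
p:=p_+(k)+\varpi\cdot y+\Phi\,,\qquad \Phi:=\zeta\,\big(\lambda(J\ell)-\lambda(Jk)-\hat\jmath\cdot Jy\big)\,.
\]
Thus $p=p_+$ for $|y|\leq2r$. By Taylor's formula, $\Phi=\cO(r^2/\rho)=\cO(r\mu/N^2)$.

Applying $G$ to the second component of $\cL v$, we get
\begin{equation}\label{schur1}
\|v_-+GT_{-+}v_+\|_{B(k,3r/2)}\leq C\cE\,,\qquad\text{and hence}\qquad\|(p+W)v_+\|_{B(k,r)}\leq C\cE\,.
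\end{equation}
Conversely, let $w_+$ be supported in $B(k,r)$. The vector $w:=(w_+,-GT_{-+}w_+)$ is supported in $B$, so the absence of quasimodes gives
\begin{equation}\label{schur2}
\gamma\|w_+\|\leq\|\cL w\|\leq\|(p+W)w_+\|+N^{-b}\|w_+\|\,.
\end{equation}

\noindent{\bf Step II) Convexity along the resonant subspace.}
Consider the tube
\[
\mathcal Z:=\{\ell\in\Z^\nu:\dist(y,\Lambda)\leq r_0\}\,.
\]
We claim that
\begin{equation}\label{wall}
p\geq N\qquad\text{on }\ \mathcal Z\cap\{r/8\leq|y|\leq r/2\}\,.
\end{equation}
Let $y'$ be the projection of $y$ on $\Lambda$. Then $r/16\leq|y'|\leq r/2$, and the number $t$ associated with $y'$ by Lemma \ref{lem:res} is at least $r/N^3$. We have $\lambda(Jk)\leq\rho+1$ and
\[
\lambda(Jk+Jy')\geq|Jk+Jy'|\geq\rho+\hat\jmath\cdot Jy'+\frac{|Jy'|^2-(\hat\jmath\cdot Jy')^2}{3\rho}\,.
\]
Since $p_+$ is Lipschitz, we deduce
\[
p(k+y)\geq t\Big(\frac{N^{-a_1}t}{3\rho}-\nu N^{-a}\mu\Big)-2N^3-Cr_0\,.
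\]
Now $t/\rho\geq\mu N^{-5}$ and $a\geq a_1+6$, so the bracket is at least $N^{-a}\mu$. The claim follows from \eqref{sizes}.
\\[1mm]
\noindent{\bf Step III) Confinement.}
Let $\cU$ and $Z$ be given by Lemma \ref{lem:magnus}, and let $z:=\cU^*1_{B(k,r)}v_+$. The commutator $[W,1_{B(k,r)}]$ is bounded and is supported within distance $N^2$ of $\{|y|=r\}$. Hence \eqref{schur1}, \eqref{nf} and \eqref{local} give
\[
\|(p+Z)z\|_{B(k,r/2)}\leq C\cE\,.
\]
The operator $Z$ commutes with $1_{\mathcal Z}$, because its harmonics lie in $\Lambda$. We can therefore apply Lemma \ref{lem:ell} on $\mathcal Z$. By \eqref{wall}, the norm of $z$ on $\mathcal Z\cap\{||y|-r/4|\leq N^2\}$ is at most $C\cE$. It follows that
\[
z':=1_{\mathcal Z\cap B(k,r/4)}\,z\qquad\text{satisfies}\qquad\|(p+Z)z'\|\leq C\cE\,.
\]
Let $w_+:=1_{B(k,r/2)}\,\cU z'$. Using \eqref{nf} and \eqref{local} once more, we find $\|(p+W)w_+\|\leq C\cE$. Then \eqref{schur2} gives $\|w_+\|\leq C\gamma^{-1}\cE$.

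On $B(k,N^2)$ we have $v_+=w_++\cU(z-z')$, and $z-z'$ vanishes on $B(k,r_0)$. By \eqref{local} we conclude that $\|v_+\|_{B(k,N^2)}\leq C\gamma^{-1}\cE$. The first inequality in \eqref{schur1} gives the same bound for $v_-(k)$.
\end{proof}

\section{The iterative scheme}

We fix the parameters
\begin{equation}\label{par}
\chi:=2A+48\,,\quad \varsigma:=\frac1{8\chi^2\tau_*}\,,\quad N_n:=\e^{-\varsigma\chi^n}\,,\quad\gamma_n:=N_n^{-\tau}\,,\qquad n\geq-1\,.
\end{equation}
Here $\tau\geq s$ is an integer, independent of $\e$, so large that
\begin{equation}\label{tau}
\gamma_{-1}\leq\e\,,\qquad N_{n+2}^{11\nu}\leq\gamma_n^{-1/20}\,.
\end{equation}
Let $\delta_n$ be the largest power of $2$ not exceeding $\gamma_{n-1}^4$, so that $2\delta_n\geq\gamma_n^{1/12}$. We also set
\[
C_*:=3c_*^{-2}\,,\qquad r_n(k):=2N_n^{A+1}+|Jk|/N_n\,.
\]
From now on $\e$ is small in terms of all these constants, uniformly in $n$.

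Let $F_n$ be the map \eqref{defF} with $H$ replaced by its Taylor polynomial of degree
\[
\mathtt d_n:=4+\lceil2(n+6)\varsigma\tau\chi^{n+1}\rceil\,.
\]
On sequences of $\ell^1$ norm $O(\e)$, this replacement changes $F$ and $D_uF$ by at most $\gamma_{n+1}^{n+6}$. For $\ell_*\in\Z^\nu$ we define the set of sites
\[
\cR(\ell_*):=\big\{(\ell_*+\sigma e_i,\sigma)\,:\,|J\ell_*+\sigma j_i|=|j_i|\big\}\,,
\]
where $e_1,\dots,e_\nu$ is the standard basis of $\Z^\nu$. For $\ell_*\in\Gamma$ it is a translate of the $2\nu$ excited sites. Let $\mathcal X$ be the set of unit vectors $\psi$ such that
\begin{equation}\label{defX}
|\la\psi,\bs\psi\ra|\geq2c_*\qquad\text{or}\qquad{\rm supp}\,\psi\subseteq\cR(\ell_*)\ \text{ for some }\ell_*\in\Gamma\,.
\end{equation}
Finally, let $\Omega_{-1}=\Omega_0$ be the set of the vectors $\omega(\xi)$, $\xi\in\mathcal K$, which satisfy \eqref{dioph}.

\begin{thm}\label{thm:iter}
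{\bf (Iterative Lemma).}
For $\e$ small there are measurable sets $\Omega_0\supseteq\Omega_1\supseteq\cdots$ such that the following holds for all $n\geq0$.
\\[1mm]
${\bf(S1)}_n$ Let $Q$ be a half-open dyadic cube of side $\delta_n$ which meets $\Omega_{n-1}$. On the complex $\delta_n$-neighbourhood of $Q$ there is a holomorphic map $\omega\mapsto u_n(\omega)$, real for real $\omega$, with $u_n$ supported in $B(0,N_n/\mathtt d_n)$ and
\[
\|F_n(u_n,\omega)\|\leq\gamma_{n+1}^{n+5}\,,\qquad \|u_n-u_{n-1}\|\leq\gamma_n^{n+3}\quad(n\geq1)\,.
\]
We denote by $\cL_n(\theta)$ and $T_n$ the operators \eqref{defL} associated with $F_n$ and $u_n$.
\\[1mm]
${\bf(S2)}_n$ For each $\omega\in\Omega_n$ and $\theta\in\R$ there is $k_*\in\Z^\nu$ such that, for all $k\in B(0,N_{n+2})$ outside $B(k_*,3C_*r_n(k_*))$ and all sequences $v$,
\begin{equation}\label{regular}
|v(k)|\leq\gamma_n^{-2}\|\cL_n(\theta)v\|_{B(k,r_n(k))}+\gamma_n\|v\|_{B(k,r_n(k))}\,.
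\end{equation}
${\bf(S3)}_n$ For each $\omega\in\Omega_n$ and $\theta\in\R$, every $\gamma_n^3$-quasimode $\psi$ of $\cL_n(\theta)$ supported in $B(0,N_{n+2})$ satisfies
\[
\dist(\psi,\mathcal X)\leq\e+\sum_{1\leq i\leq n}\gamma_i^{1/2}\leq c_*/2\,.
\]
\end{thm}

\subsection{Proof of Theorem \ref{thm:iter}}

\paragraph{Proof of ${\bf(S1)}_0$.}
We substitute $u=\e w$ and $\omega=\omega(\xi)$ in $F_0=0$. We divide the equations with $\ell\in\{e_1,\dots,e_\nu\}$ by $\e^3$, and the others by $\e$. The resulting system is polynomial in $\e$. By \eqref{omega}, at $\e=0$ it is solved by $w^0:=\sum_i\sqrt{\xi_i}\,1_{\{e_i\}}$.

The linearization at $w^0$ is block triangular. On the indices $e_1,\dots,e_\nu$ its diagonal block is the invertible matrix $2gM(\xi)$. On the other indices it is diagonal, with entries $\lambda(J\ell)-\omega^0\cdot\ell$. These do not vanish, by \eqref{assJ} and Lemma \ref{lem:arith}-$(i)$.

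Hence there is a formal solution $\sum_q\e^qw^q(\xi)$, whose coefficients are finitely supported, real for real $\xi$, and holomorphic near $[1,2]^\nu$. Since $\gamma_1^5$ is a fixed power of $\e$, a truncation at a fixed order gives $u_0=\e w^0+O(\e^2)$ as required. The range of $T_0$ is bounded independently of $\e$.

\paragraph{Proof of ${\bf(S2)}_0$ and ${\bf(S3)}_0$.}
Let $\mathcal Y$ be the set of sites $(\ell,\sigma)$ with $|\ell|\leq2N_2$ and $|p_\sigma(\ell)|<\e^{1/2}$. Two distinct sites of $\mathcal Y$ satisfy
\[
\big|\omega^0\cdot(\ell-\ell')-\sigma\lambda(J\ell)+\sigma'\lambda(J\ell')\big|\leq3\e^{1/2}\,.
\]
By Lemma \ref{lem:arith}-$(i)$ and the choice of $\varsigma$, the left-hand side vanishes. Linear independence then forces $|J\ell|=|j_i|$, $|J\ell'|=|j_{i'}|$ and $\ell-\sigma e_i=\ell'-\sigma'e_{i'}$ for some $i,i'$. So either $\mathcal Y$ has at most one element, or $\mathcal Y\subseteq\cR(\ell_*)$ for some $\ell_*\in\Z^\nu$.

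Since $\|T_0\|\leq C\e^2$, Lemma \ref{lem:ell} gives \eqref{regular} at all points of $B(0,N_2)$ at distance at least $N_0$ from $\mathcal Y$. This proves ${\bf(S2)}_0$.

A quasimode $\psi$ as in ${\bf(S3)}_0$ has norm $O(\e^{3/2})$ outside $\mathcal Y$. The claim follows at once, unless $\mathcal Y\subseteq\cR(\ell_*)$ with $J\ell_*\neq0$. In that case each index $i$ occurs in $\cR(\ell_*)$ with at most one sign, by the parallelogram identity. Let $I$ be the set of the indices which occur, and $\Sigma$ the diagonal matrix of their signs. At order $\e^2$, only the term $h_{22}|u|^4$ of $H$ contributes to the compression of $\cL_0(\theta)$ to $\cR(\ell_*)$. By \eqref{omega} this compression equals
\[
g\e^2M_I(\xi)-(\theta+\omega\cdot\ell_*)\Sigma+O(\e^3)\,.
\]
It maps the restriction of $\psi$ to a vector of norm $O(\e^3)$. By Lemma \ref{lem:blocks}, the normalized restriction belongs to $\mathcal X$. This proves ${\bf(S3)}_0$.

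\paragraph{Consequences of the inductive statements.}
Assume ${\bf(S1)}_i$ for $i\leq n$. By the Cauchy estimates and \eqref{tau}, on the real cubes we have
\begin{equation}\label{Tn}
\|T_n-T_{n-1}\|\leq\gamma_n^3\quad(n\geq1)\,,\qquad |\pa_\omega^\beta T_n|_1\leq C\e^{2-2|\beta|}\quad(|\beta|\leq2)\,.
\end{equation}
Similarly $u_n=\e w^0+O(\e^2)$, and this remains true after multiplication by $\ell_i$ or differentiation in $\xi_i$.

\begin{lem}\label{lem:tang}
{\bf (Quasimodes on the excited sites).}
Assume ${\bf(S1)}_i$ for $i\leq n$. Let $\psi$ be a $\gamma_n$-quasimode of $\cL_n(\theta)$, at distance at most $1/10$ from a unit vector supported in $\cR(\ell_*)$, where $\ell_*\in\Gamma$. Then $|\theta+\omega\cdot\ell_*|\leq\gamma_n^{1/3}$. If $\theta=0$, then $\psi$ is not symmetric.
\end{lem}
\begin{proof}
For the first claim we translate to $\ell_*=0$. Let
\[
\phi_i:=(\e\sqrt{\xi_i})^{-1}\ell_i\,\mathbf u_n\,,\qquad \tilde\phi_i:=2\e^{-1}\sqrt{\xi_i}\,\pa_{\xi_i}\mathbf u_n\,.
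\]
Up to $O(\e)$, these are the difference and the sum of the unit vectors at the sites $(e_i,+)$ and $(-e_i,-)$. We differentiate the equation with respect to translations in $\vf$ and with respect to $\xi$. By ${\bf(S1)}_n$ we obtain
\[
\cL_n(0)\phi_i=O(\gamma_n)\,,\qquad \cL_n(0)\tilde\phi_i=2g\e^2\sum_kM_{ik}\,\bs\phi_k+O(\gamma_n)\,.
\]
Let $z_i:=\la\bs\phi_i,\psi\ra$ and $\tilde z_i:=\la\bs\tilde\phi_i,\psi\ra$. Then $|z|^2+|\tilde z|^2\geq1$. Pairing $\cL_n(\theta)\psi$ with $\phi_i$ and $\tilde\phi_i$, we find
\begin{equation}\label{jordan}
\theta z=O(\gamma_n)\,,\qquad 2g\e^2Mz-\theta\tilde z=O(\gamma_n)\,.
\end{equation}
It follows that $\theta^2=O(\gamma_n)$.

Now let $\theta=0$ and suppose that $\psi$ is symmetric. Then $\psi$ is also concentrated on $\cR(-\ell_*)$. The two sets must meet, so $2\ell_*=\pm(e_i-e_k)$ for some $i,k$, and therefore $\ell_*=0$. Moreover $\tilde z=0$, because $\tilde\phi_i$ and $\psi$ are both symmetric. By \eqref{jordan} we have $z=O(\gamma_n\e^{-2})$, a contradiction.
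\end{proof}

\begin{lem}\label{lem:cut}
{\bf (Sharp cut-off).}
Assume ${\bf(S2)}_n$. Let $\omega\in\Omega_n$, $\theta\in\R$ and $N_n^{A+2}\leq R\leq N_{n+2}$, and let $\mathcal A:=\{R/8<|\ell|\leq R\}$. There is $R'\in\{R/4,R/2\}$ such that, for all $v$ and all $\eta\in[0,\gamma_n^3]$,
\[
\big\|[T_n,1_{B(0,R')}]v\big\|\leq\gamma_n^{-3}\|(\cL_n(\theta)-\im\eta)v\|_{\mathcal A}+\gamma_{n+1}^3\|v\|_{\mathcal A}\,.
\]
\end{lem}
\begin{proof}
On $B(0,R)$ we have $r_n(k)\leq L:=CR/N_n$. If the exceptional ball of ${\bf(S2)}_n$ meets $B(0,R)$, its radius is $O(R/N_n)$. So, for one of the two values of $R'$, it does not meet the shell $\{||\ell|-R'|\leq R/20\}\subset\mathcal A$.

Let $X_i:=\{||\ell|-R'|\leq iL\}$. For $i\leq6\chi+1$ these sets are contained in that shell. Summing \eqref{regular} over $X_i$ and using \eqref{tau}, we get
\[
\|v\|_{X_i}\leq\tfrac12\gamma_n^{-3}\|(\cL_n(\theta)-\im\eta)v\|_{\mathcal A}+\gamma_n^{1/2}\|v\|_{X_{i+1}}\,.
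\]
We iterate this inequality $6\chi$ times. Since $\|[T_n,1_{B(0,R')}]v\|\leq\|v\|_{X_1}$, the claim follows.
\end{proof}

\begin{lem}\label{lem:inv}
{\bf (Approximate inverse).}
Assume the statements of Theorem \ref{thm:iter} up to the step $n$. Let $\omega\in\Omega_n$ and $N_n^{A+2}\leq R\leq N_{n+2}$. There is a real matrix $\mathcal T_R$, mapping sequences supported in $B(0,R/8)$ to sequences supported in $B(0,R)$, such that
\[
\|\mathcal T_Rh\|\leq C\gamma_n^{-3}\|h\|\,,\qquad \|D_uF_n(u_n,\omega)\mathcal T_Rh-h\|\leq\gamma_n\|h\|\,.
\]
\end{lem}
\begin{proof}
A symmetric vector has zero Krein signature. By ${\bf(S3)}_n$ and Lemma \ref{lem:tang}, there is therefore no symmetric $\gamma_n^3$-quasimode of $\cL_n(0)$ supported in $B(0,N_{n+2})$.

Let $h$ be real, let $\eta:=\gamma_n^5$, and let $R'$ be given by Lemma \ref{lem:cut} with $\theta=0$. We set
\[
v:=(\cL_n(0)-\im\eta)^{-1}\mathbf h\,,\qquad v':=1_{B(0,R')}v\,.
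\]
Both vectors are symmetric, and $\|v\|\leq\eta^{-1}\|\mathbf h\|$ by self-adjointness. Since $\mathbf h$ vanishes on $\mathcal A$, Lemma \ref{lem:cut} gives
\[
\|\cL_n(0)v'-\mathbf h\|\leq\gamma_n^5\|v'\|+\gamma_n^2\|\mathbf h\|\,.
\]
We also know that $\gamma_n^3\|v'\|\leq\|\cL_n(0)v'\|$. Hence $\|v'\|\leq3\gamma_n^{-3}\|\mathbf h\|$, and $\mathcal T_Rh:={\rm Re}\,v'_+$ has the required properties.
\end{proof}

\paragraph{The new approximate solution.}
We assume the three statements up to the step $n$ and prove ${\bf(S1)}_{n+1}$. Let $Q$ be a dyadic cube of side $\delta_{n+1}$ containing a point $\omega_*\in\Omega_n$. We use the operators $\mathcal T_R$ constructed at $\omega_*$. Let
\[
q:=2\chi^2(n+6)\,,\qquad R_i:=(8\mathtt d_{n+1})^iN_{n+1}^{1/2}\,.
\]
We have $q\log(8\mathtt d_{n+1})\leq C(n+1)^2\leq\frac12\log N_{n+1}$. Hence $N_n^{A+2}\leq R_0\leq R_q\leq N_{n+1}$. For $\omega$ in the complex $\delta_{n+1}$-neighbourhood of $Q$ we define
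\[
u^{(0)}:=u_n(\omega)\,,\qquad u^{(i+1)}:=u^{(i)}-\mathcal T_{R_i}F_{n+1}(u^{(i)},\omega)\,,\qquad u_{n+1}:=u^{(q)}\,.
\]
By induction $F_{n+1}(u^{(i)},\omega)$ is supported in $B(0,R_i/8)$. So $u_{n+1}$ is well defined and holomorphic, it is real for real $\omega$, and it has the required support.

Let $E_i:=\|F_{n+1}(u^{(i)},\omega)\|$, so that $E_0\leq2\gamma_{n+1}^{n+5}$. Suppose that $E_{i'}\leq\gamma_n^{i'/2}E_0$ for all $i'\leq i$. Then $u^{(i)}$ and $u^{(i+1)}$ are within $C\gamma_n^{-3}E_0\leq\gamma_{n+1}^{n+4}$ of $u_n(\omega)$. By the Cauchy estimates,
\[
|\omega-\omega_*|+\|u_n(\omega)-u_n(\omega_*)\|\leq C\delta_{n+1}/\delta_n\leq C\gamma_n^{4-1/12}\,.
\]
Consider $D_uF_{n+1}(\cdot,\omega)$ along the segment from $u^{(i)}$ to $u^{(i+1)}$, acting on sequences supported in $B(0,N_{n+1})$. By \eqref{tau}, it differs from $D_uF_n(u_n(\omega_*),\omega_*)$ by at most $\gamma_n^{4-1/4}$. Lemma \ref{lem:inv} now gives
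\[
E_{i+1}\leq(\gamma_n+C\gamma_n^{1/4})E_i\leq\gamma_n^{1/2}E_i\,.
\]
Therefore $E_q\leq\gamma_n^{q/2}=\gamma_{n+2}^{n+6}$, which proves ${\bf(S1)}_{n+1}$.

\paragraph{The iterative step.}
Let $n\geq1$. We assume the three statements up to the step $n-1$, and hence also ${\bf(S1)}_n$. We now define $\Omega_n$ and prove ${\bf(S2)}_n$ and ${\bf(S3)}_n$.

Let $R:=N_n^{A+1}$. We consider two families of balls, with centers $|k|\leq2N_{n+2}$:
\begin{align*}
&\text{\emph{low balls}}&&B(k,R)\,,&&k\in\Gamma\,;\\
&\text{\emph{high balls}}&&B(k,|Jk|/N_n)\,,&&k\in\Z^\nu\,,\ |Jk|\geq N_n^A\,.
\end{align*}
Such a ball is \emph{$\theta$-resonant} if it supports a $\gamma_n$-quasimode of $\cL_n(\theta)$. We define $\Omega_n$ as the set of $\omega\in\Omega_{n-1}$ which satisfy, for every $\theta\in\R$, the second order Melnikov condition
\begin{equation}\label{meln}
B(k,r)\,,\ B(k',r')\ \text{ both $\theta$-resonant}\quad\Longrightarrow\quad|k-k'|<C_*(r+r')\,.
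\end{equation}
This condition is open in each cube, so $\Omega_n$ is measurable. We fix $\omega\in\Omega_n$ and $\theta\in\R$.

We first show that \eqref{regular} holds at each point $\ell\in B(0,N_{n+2})$ which lies in no resonant ball. If $|J\ell|\geq N_n^A$, this is Theorem \ref{thm:high} with $N=N_n$, $\gamma=\gamma_n$ and $b=3\tau$. Otherwise, by \eqref{distGamma}, there is a low ball $B=B(k,R)$ with $|\ell-k|\leq R/4$, and it is not resonant. Let $B'=B(k,R')$ be given by Lemma \ref{lem:cut} at the step $n-1$, applied to $\theta+\omega\cdot k$ and translated by $k$. Using \eqref{Tn}, we obtain
\begin{align*}
\gamma_n|v(\ell)|&\leq\|\cL_n(\theta)1_{B'}v\|\\
&\leq\|\cL_n(\theta)v\|_B+\gamma_{n-1}^{-3}\|\cL_{n-1}(\theta)v\|_B+3\gamma_n^3\|v\|_B\\
&\leq2\gamma_{n-1}^{-3}\|\cL_n(\theta)v\|_B+\gamma_n^2\|v\|_{B(k,R+N_n)}\,.
\end{align*}
This implies \eqref{regular} at $\ell$.

Next we locate the resonant balls. If some low ball is resonant, we call it $B(k_*,r_*)$. Otherwise we let $B(k_*,r_*)$ be a resonant high ball of maximal radius, or $B(0,R)$ if no ball is resonant. In the first case, a resonant high ball $B(k,r)$ has $r=|J(k-k_*)|/N_n\leq|k-k_*|/(2C_*)$, so \eqref{meln} forces $r\leq R$. In all cases, then, $r_*$ is the largest resonant radius. By \eqref{meln}, every resonant ball is contained in $B(k_*,3C_*r_*)$. This proves ${\bf(S2)}_n$.

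Finally, let $\psi$ be as in ${\bf(S3)}_n$. By \eqref{regular} and \eqref{tau}, its norm outside $B(k_*,3C_*r_*)$ is at most $\gamma_n^{3/4}$. Let $\psi'$ be the normalized restriction of $\psi$ to $B(k_*,6C_*r_*)$. Since $r_*\geq N_n$, we have
\[
\|\psi-\psi'\|\leq\gamma_n^{1/2}\,,\qquad\|\cL_n(\theta)\psi'\|\leq\gamma_n^{1/2}\,.
\]
If $B(k_*,r_*)$ is a high ball, then $\psi'\in\mathcal X$ by Lemma \ref{lem:sign}. If it is a low ball, then $\psi'$ is a $\gamma_{n-1}^3$-quasimode of $\cL_{n-1}(\theta)$ supported in $B(k_*,N_{n+1})$. The set $\mathcal X$ is invariant under translations by $\Gamma$, so ${\bf(S3)}_{n-1}$ applies to $\psi'$. In both cases ${\bf(S3)}_n$ follows, and Theorem \ref{thm:iter} is proved.\qed

\subsection{Melnikov conditions and measure estimates}

\begin{thm}\label{thm:meas}
{\bf (Measure estimates).}
For all $n\geq1$ we have $\meas(\Omega_{n-1}\setminus\Omega_n)\leq C\e^{2\nu}\gamma_n^{1/5}$.
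\end{thm}

We use a transversality lemma which involves only one approximate null vector at a time.

\begin{lem}\label{lem:gram}
Let $\mathsf A(t)$ be a $C^2$ family of Hermitian $\mathsf n\times\mathsf n$ matrices on an interval $I$, with $|I|\sup\|\mathsf A''\|\leq1$. Let $E$ be the set of $t\in I$ for which some unit vector $\psi$ satisfies $\|\mathsf A(t)\psi\|\leq\gamma$ and $|\la\psi,\mathsf A'(t)\psi\ra|\geq1$. Then $\meas(E)\leq256\,\mathsf n^3\gamma$.
\end{lem}
\begin{proof}
We divide $I$ into $8\mathsf n$ equal intervals. On each of them $\mathsf A'$ varies by at most $1/(8\mathsf n)$. Suppose that one of them contains points $t_0,\dots,t_{\mathsf n}\in E$ at mutual distance at least $16\mathsf n\gamma$, with associated vectors $\psi_0,\dots,\psi_{\mathsf n}$. Since $|\la\psi_i,(\mathsf A(t_i)-\mathsf A(t_k))\psi_k\ra|\leq2\gamma$, we have
\[
|\la\psi_i,\mathsf A'(t_0)\psi_k\ra|\leq\frac1{4\mathsf n}\quad(i\neq k)\,,\qquad|\la\psi_i,\mathsf A'(t_0)\psi_i\ra|\geq\frac78\,.
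\]
This matrix of size $\mathsf n+1$ is strictly diagonally dominant and has rank at most $\mathsf n$, which is impossible. So $E$ is covered by $8\mathsf n^2$ intervals of length $32\mathsf n\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:meas}]
We work in a cube $Q$ of ${\bf(S1)}_n$. Let $\omega\in\Omega_{n-1}\cap Q$ and let $B(k,r)$ be a $\theta$-resonant ball, with quasimode $\psi$. For a high ball we apply Lemma \ref{lem:sign}. For a low ball we apply \eqref{Tn}, ${\bf(S3)}_{n-1}$ and Lemma \ref{lem:tang}. We find that one of the following cases occurs.
\begin{itemize}
\item We have $|\la\psi,\bs\psi\ra|\geq c_*$. We then let $\mathsf L(\omega)$ and $\Sigma$ be the compressions of $\cL_n(0)$ and $\bs$ to $B(k,r)$.
\item We have $|\theta+\omega\cdot\ell_*|\leq\gamma_n^{1/3}$ for some $\ell_*\in B(k,r+1)$. We then take the scalars $\mathsf L(\omega):=-\omega\cdot\ell_*$ and $\Sigma:=1$, and we replace $\psi$ by $1$.
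\end{itemize}
In both cases, for each unit vector $e\in\R^\nu$, \eqref{Tn} gives
\[
\|(\mathsf L-\theta\Sigma)\psi\|\leq\gamma_n^{1/3}\,,\qquad|\la\psi,\Sigma\psi\ra|\geq c_*\,,\qquad\|e\cdot\pa_\omega\mathsf L+(e\cdot k)\Sigma\|\leq2r\,.
\]
Suppose that \eqref{meln} fails for $B(k,r)$ and $B(k',r')$, and mark with a prime the objects associated with the second ball. The Hermitian matrix
\[
\mathsf A(\omega):=\mathsf L\otimes\Sigma'-\Sigma\otimes\mathsf L'=(\mathsf L-\theta\Sigma)\otimes\Sigma'-\Sigma\otimes(\mathsf L'-\theta\Sigma')
\]
does not depend on $\theta$. Let $\Psi:=\psi\otimes\psi'$ and $e:=(k-k')/|k-k'|$. Then
\[
\|\mathsf A\Psi\|\leq2\gamma_n^{1/3}\,,\qquad|\la\Psi,(e\cdot\pa_\omega\mathsf A)\Psi\ra|\geq c_*^2|k-k'|-2(r+r')\geq1\,.
\]
The second derivatives of $\mathsf A$ are $O(\e^{-2})$, and $\delta_n\leq\e^4$. So Lemma \ref{lem:gram} applies on each segment of $Q$ parallel to $e$.

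The size of $\mathsf A$ is at most $CN_{n+2}^{2\nu}$, and there are at most $CN_{n+2}^{4\nu}$ possible families $\mathsf A(\cdot)$. By Fubini's theorem and \eqref{tau},
\[
\frac{\meas\big(Q\cap\Omega_{n-1}\setminus\Omega_n\big)}{\meas(Q)}\leq CN_{n+2}^{10\nu}\gamma_n^{1/3}\delta_n^{-1}\leq\gamma_n^{\frac13-\frac1{12}-\frac1{20}}=\gamma_n^{1/5}\,.
\]
The cubes have total volume $O(\e^{2\nu})$, and the theorem follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:end}

Let $\mathcal C_\e:=\{\xi\in\mathcal K:\omega(\xi)\in\bigcap_n\Omega_n\}$. By Lemmas \ref{lem:arith} and \ref{lem:blocks} and Theorem \ref{thm:meas}, for $\e$ small we have
\[
\meas(\mathcal C_\e)\geq1-\frac\kappa2-C\e-C\sum_{n\geq1}\gamma_n^{1/5}\geq1-\kappa\,.
\]
Let $\xi\in\mathcal C_\e$, and let $U_n$ be the trigonometric polynomial with coefficients $u_n(\omega(\xi))$. By ${\bf(S1)}_n$, for each $s'\geq0$,
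\[
\|U_n-U_{n-1}\|_{H^{s'}}\leq N_n^{s'-\tau(n+3)}\,.
\]
Hence $U_n$ converges in $C^\infty(\T^\nu)$ to a function $U$. Since $\tau\geq s$, we have $\|U-U_0\|_{H^s}\leq\e^2$. Passing to the limit in $\|F_n(u_n,\omega)\|\leq\gamma_{n+1}^{n+5}$ gives $F(u,\omega)=0$, so \eqref{ansatz} solves \eqref{HW}. The vector $\omega$ is Diophantine by \eqref{dioph}.\qed

\appendix
\section{Technical results on the frequencies}\label{app}

\noindent{\bf Proof of Lemma \ref{lem:arith}.}
By \eqref{assM} the number $m$ is transcendental. Let $n_1,\dots,n_q$ be distinct non-negative integers and $\lambda_i:=\sqrt{n_i+m}$. No non-empty product of distinct polynomials $X+n_i$ is a square in $\mathbb Q(X)$. Hence the square-free monomials in $\lambda_1,\dots,\lambda_q$ form a basis of $\mathbb Q(m,\lambda_1,\dots,\lambda_q)$ over $\mathbb Q(m)$. This proves the linear independence.

Now let $q\leq\nu+2$ and $n_i\leq CN^2$. Let $z\neq0$ be a polynomial of degree at most two in the $\lambda_i$, with integer coefficients of size $O(N)$. The product of its $2^q$ conjugates equals $P(m)$, where $P\in\Z[X]$ is non-zero, has bounded degree, and has height at most $N^C$. Each conjugate is at most $N^C$ in modulus. By \eqref{assM} we get $|z|\geq N^{-\tau_*}$ for a suitable $\tau_*$, which proves $(i)$.

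The same bound applies to $z=n_0-\mathsf S\omega^0\cdot\omega^0$. Indeed, by \eqref{assJ} its component on the basis element $1$ is $n_0-\sum_i\mathsf S_{ii}(|j_i|^2+m)$, and this is not zero because ${\rm tr}\,\mathsf S>0$. Replacing $\omega^0$ by $\omega$ changes $z$ by $O(N\e^2)$. So \eqref{dioph} holds for all $\xi$ when $N\leq\e^{-1/(\tau_*+1)}$ and $\tau_0\geq\tau_*+1$.

For larger $N$ we use that $\mathsf S_{ii}\geq1$ for some $i$. The set of $\omega$, with $|\omega-\omega^0|\leq1$, where one of the inequalities \eqref{dioph} fails has therefore measure $O(N^{-\tau_0/2})$. Summing over $n_0$, $\mathsf S$ and $N>\e^{-1/(\tau_*+1)}$, we obtain $O(\e^{2\nu+1})$ if $\tau_0$ is large enough. This proves $(ii)$.\qed
\\[2mm]
\noindent{\bf Proof of Lemma \ref{lem:blocks}.}
The discriminant of the characteristic polynomial of $\Sigma M_I$ is a polynomial in the variables $\sqrt{\xi_i}$, $i\in I$. We show by induction on $|I|$ that it is not identically zero, the case $|I|=1$ being trivial. When one variable vanishes, $\Sigma M_I$ is the direct sum of $0$ and of a smaller matrix of the same type. The latter is invertible for positive $\xi_i$, and by induction its spectrum is generically simple. So the spectrum of the direct sum is generically simple as well.

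We choose $\mathcal K$ disjoint from the zero sets of these finitely many discriminants. Let $\xi\in\mathcal K$, and let $(M_I-t\Sigma)z=0$ with $t$ real and $z\neq0$. Then $z$ and $(\Sigma z)^*$ are right and left eigenvectors of $\Sigma M_I$ for the same simple eigenvalue. Hence $\la z,\Sigma z\ra\neq0$. The existence of $c_*$ follows by compactness, since only bounded values of $t$ are relevant.\qed

\end{document}
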